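\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\e}{\mathrm e}
\newcommand{\de}{\partial}
\newcommand{\ddt}{\frac{\mathrm d}{\mathrm dt}}
\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\G}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fp}{\mathfrak p}
\newcommand{\bff}{\mathbf f}
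\newcommand{\jap}[1]{\langle #1\rangle}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\renewcommand{\Re}{\operatorname{Re}}

\title[Inviscid damping and wave breaking in Boussinesq]{The Gevrey threshold for inviscid damping and wave breaking near the stratified Couette flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Inviscid damping, secondary instability, stratified fluids, Gevrey regularity}
\subjclass[2020]{35Q35, 76E05, 76B70}

\begin{document}

\begin{abstract}
We determine how long inviscid damping survives in the two-dimensional inviscid Boussinesq equations near a stably stratified Couette flow. For Richardson number $\beta^2>1/4$ and perturbations of size $\eps$ in the Gevrey class $1/s$, $s>1/2$, Bedrossian, Bianchini, Coti Zelati and Dolce proved damping up to times of order $\eps^{-2}$. We show that the true time scale is $\eps^{-2/(3-4s)+o(1)}$ if $s<3/4$, and that damping holds for all time if $s>3/4$. The same dichotomy holds at every positive Richardson number, with critical index $\frac34+\frac12\Re\sqrt{1/4-\beta^2}$. Below the threshold, damping is ended by a secondary Kelvin--Helmholtz instability. The proof rests on (A) an estimate for the Lagrangian displacement, which reveals a cancellation at long wavelengths; (B) a lower bound for the growth of wave packets on thin, slowly varying shear layers, which needs no gap between growth rates; (C) a passage from linear to nonlinear instability which needs no sharp bound on the propagator.
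\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We consider an ideal incompressible fluid in the strip $\TT\times\RR$, under gravity and in the Boussinesq approximation. In suitable units, its velocity $U$, pressure $P$ and density variation $\rho$ solve
\begin{equation}\label{eq:B}
DU+\nabla P+\beta^2\rho\,e_y=0,\qquad D\rho=0,\qquad \dv U=0,\qquad D=\de_t+U\cdot\nabla .
\end{equation}
The stably stratified Couette flow is the steady state $U=(y,0)$, $\rho=-y$. Its Richardson number is $\beta^2>0$. Writing $U=(y,0)+u$ and $\rho=-y+\theta$, we obtain
\begin{equation}\label{eq:pert}
\begin{cases}
\de_tu+y\de_xu+(u^y,0)+\nabla p+\beta^2\theta e_y=-u\cdot\nabla u,\qquad \dv u=0,\\
\de_t\theta+y\de_x\theta-u^y=-u\cdot\nabla\theta .
\end{cases}
\end{equation}
We denote the vorticity of the perturbation by $\omega=\de_xu^y-\de_yu^x$.

This is the simplest model of internal waves in a sheared ocean or atmosphere. The criterion of Miles and Howard \cite{Miles,Howard} excludes unstable eigenvalues when $\beta^2>1/4$, but the linearized dynamics are not uniformly bounded. Set
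\[
a=\frac12+\Re\sqrt{\frac14-\beta^2}\ \in\Big[\frac12,1\Big).
\]
In the linearized problem the vorticity grows like $t^a$, the $x$-dependent parts of $u^x$ and $\theta$ decay like $t^{a-1}$, and $u^y$ decays like $t^{a-2}$, with a logarithmic correction at $\beta=1/2$ \cite{Hartman,YL}. The decay of the velocity is called \emph{inviscid damping}. Other stratified shear flows are treated in \cite{BCZD,EN}.

For homogeneous fluids, the nonlinear problem has a known regularity threshold. Damping near the Couette flow holds globally in the Gevrey classes $1/s$ with $s>1/2$ by Bedrossian and Masmoudi \cite{BM}, and Deng and Masmoudi \cite{DM} showed that the exponent $1/2$ cannot be lowered. See \cite{IJ,MZ,HIZ} for monotone shears and boundaries, and \cite{MSZ} for the Boussinesq system with viscosity.

For \eqref{eq:pert}, the growth of the vorticity is a new obstacle. Bedrossian, Bianchini, Coti Zelati and Dolce \cite{BBCZD} proved that for $\beta>1/2$, $s>1/2$ and data of size $\eps$, the linear rates persist for $t\le c\eps^{-2}$. At that time the vorticity and density gradient of the wave become comparable with those of the background. They conjectured that a secondary instability then takes the solution out of the linear regime. Zillinger \cite{Zi} studied a simplified linearization around explicit waves on the same time scale. To our knowledge, the literature contains neither a proof of this instability nor a damping result for later times.

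\subsection{The main result}
We show that the outcome depends on the regularity of the data, and we find the threshold and the time scale. For $0<s\le1$ and $\lambda>0$, let
\[
\|f\|_{\G^\lambda_s}^2=\sum_{k\in\ZZ}\int_\RR \e^{2\lambda\jap{\xi}^s}|\widehat f(\xi)|^2\,\mathrm d\eta,\qquad \xi=(k,\eta).
\]
Define the \emph{damping time} $T_{s,\lambda}(\eps)$ as the supremum of all $T$ such that every datum with $\|(u^{in},\theta^{in})\|_{\G^\lambda_s}\le\eps$ generates a smooth solution of \eqref{eq:pert} on $[0,T]$ with
\begin{equation}\label{eq:crit}
t\,\|u^y(t)\|_{L^\infty}\le1,\qquad 0\le t\le T .
\end{equation}
This is a very weak form of damping: in the linear theory, the left-hand side is $O(\eps)$ and tends to zero. The critical index is
\[
s_*=\frac{1+a}2=\frac34+\frac12\Re\sqrt{\frac14-\beta^2}.
\]

\begin{theorem}\label{thm:main}
Let $\beta>0$, $\lambda>0$ and $1/2<s\le1$.
\begin{itemize}
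\item[(i)] If $s>s_*$, then $T_{s,\lambda}(\eps)=\infty$ for all small $\eps$.
\item[(ii)] If $s<s_*$, then $T_{s,\lambda}(\eps)=\eps^{-\frac1{2(s_*-s)}+o(1)}$ as $\eps\to0$.
\end{itemize}
In particular, for $\beta\ge1/2$ the threshold is the Gevrey class $4/3$, and the damping time for $1/2<s<3/4$ is $\eps^{-2/(3-4s)+o(1)}$.
\end{theorem}

Theorem \ref{thm:main} follows from two more precise statements. We write $f_0$ for the average of $f$ in $x$, and $f_{\ne}=f-f_0$.

\begin{theorem}[Damping]\label{thm:stab}
Let $\beta>0$, $1/2<s<1$, $\lambda_0>\lambda'>0$, and let $\delta>0$ be small. There is $\eps_0>0$ such that, if $\|(u^{in},\theta^{in})\|_{\G_s^{\lambda_0}}\le\eps\le\eps_0$, the solution of \eqref{eq:pert} is smooth on
\[
J=\{t\ge0:\ \eps\jap t^{2(s_*-s)+3\delta}\le1\}.
\]
There is a function $h(t,v)$ such that, in the coordinates $(z,v)$ given by $x=z+tv$, $y=v+h(t,v)$,
\begin{equation}\label{eq:gev}
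\|(h,u_0^x,\theta_0)\|_{\G^{\lambda'}_s}\lesssim\eps,\qquad \|\omega\|_{\G^{\lambda'}_s}+\jap t\|\theta_{\ne}\|_{\G^{\lambda'}_s}\lesssim\eps\jap t^{a+\delta}\qquad\text{on }J.
\end{equation}
Moreover, in the norm of $L^2\cap L^\infty$,
\begin{equation}\label{eq:rates}
\|\omega\|+\jap t\|(u^x_{\ne},\theta_{\ne})\|+\jap t^2\|u^y\|\lesssim\eps\jap t^{a+\delta}\qquad\text{on }J.
\end{equation}
If $\beta>1/2$, the right-hand side of \eqref{eq:rates} can be replaced by $\eps\jap t^{1/2}$. If $J=[0,\infty)$, then $u^x_0$ and $\theta_0$ converge uniformly as $t\to\infty$.
\end{theorem}

\begin{theorem}[Breaking]\label{thm:break}
Let $\beta>0$, $0<s<s_*$, $\lambda>0$, $\delta>0$ and $0<\alpha<\min\{a,2(s_*-s)\}$. There is $c>0$ such that for every large $T$ there are a time $t_\sharp\in[cT,2T]$ and a smooth solution of \eqref{eq:pert} on $[0,t_\sharp]$ with
\[
\|(u^{in},\theta^{in})\|_{\G^\lambda_s}\le T^{-\alpha+\delta},\qquad \|u^y(t_\sharp)\|_{L^\infty}\ge T^{-\alpha}\,T^{a-1-\delta}.
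\]
\end{theorem}

Up to arbitrarily small powers of $T$, the vertical velocity in Theorem \ref{thm:break} exceeds the linear prediction by a factor $T$. It is thus as large as the horizontal velocity of the linear wave. This is the scaling of a Kelvin--Helmholtz billow, and it is what we mean by breaking.

The theorem confirms the secondary instability conjectured in \cite{BBCZD} for every $s<3/4$. However, its time scale approaches $\eps^{-2}$ only as $s\downarrow1/2$, and for $s>3/4$ it never occurs. The instability that we construct is driven by the shear of the wave, and buoyancy enters it only at lower order. The Miles--Howard value $\beta^2=1/4$ does not separate stability from instability: it is the point below which $s_*$ starts to increase.

At the endpoint $s=s_*$, Theorem \ref{thm:stab} gives a damping time longer than every power of $1/\eps$, and we do not decide whether it is infinite. We make no claim about the dynamics after the time $t_\sharp$.

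\subsection{Organization of the article}
Section \ref{sec:outline} introduces the coordinates, explains the mechanism and states two propositions, from which the theorems are deduced in Section \ref{sec:proof}. The first proposition is proved in Sections \ref{sec:weights} and \ref{sec:step}. The second is proved in Sections \ref{sec:wave}--\ref{sec:back}, using Theorem \ref{thm:stab}.

\subsection{Notations and conventions}
We write $\jap\xi=(1+|\xi|^2)^{1/2}$, and $\|\cdot\|$ is the $L^2$ norm. The symbols $\nabla$, $\nabla^\perp=(-\de_y,\de_x)$, $\dv$, $\Delta$ and $\{f,g\}=\nabla^\perp f\cdot\nabla g$ always refer to the physical variables $(x,y)$. The orthogonal projection of $L^2$ onto gradients is $\QQ$, and $\PP=1-\QQ$. Note that $(\QQ F)_0=(0,F^y_0)$.

Fourier multipliers act in the variables $(z,v)$, which equal $(x,y)$ at $t=0$. We set
\[
\|f\|_{\lambda,\sigma}=\|\jap\xi^\sigma\e^{\lambda\jap\xi^s}\widehat f\|,\qquad \|f\|_\lambda=\|f\|_{\lambda,0},\qquad \fp=k^2+(\eta-kt)^2,
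\]
and $\Pi_K$ is the projection onto $\jap\xi\le K$.

The number $\delta$ is small in terms of $\beta,s,\alpha$, and $\gamma=1-a-\delta>0$. Constants are independent of $\eps$ and $T$. In powers $T^{C\delta}$, the constant $C$ is absolute. The symbol $o(\cdot)$ refers to $T\to\infty$ with all other parameters fixed.

A solution is smooth if $(u,\theta)$ is continuous in time with values in every $H^n$. We use the standard local theory: smooth solutions continue while $\nabla(u,\theta)$ is bounded, and Gevrey regularity propagates with a continuously decreasing radius (see \cite{LO,BM}). Accordingly we give only a priori estimates.

\section{Outline of the proof}\label{sec:outline}

\subsection{Change of coordinates}
A small function $h(t,v)$, continuous and piecewise smooth in $t$, defines a \emph{frame}
\[
x=z+tv,\qquad y=v+h(t,v),\qquad j=(1+\de_vh)^{-1},\qquad \nu=-j\de_th .
\]
In a frame,
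\begin{equation}\label{eq:der}
\de_x=\de_z,\qquad \de_y=j(\de_v-t\de_z),\qquad \{f,g\}=j(\de_zf\,\de_vg-\de_vf\,\de_zg).
\end{equation}
Write $u_{\ne}=\nabla^\perp\psi$ with $\psi_0=0$, and $U^x_0=v+\mu$, so that $u_0^x=\mu-h$. With $\de_t$ taken at fixed $(z,v)$,
\[
D=\de_t+V\cdot\nabla_{z,v},\qquad V=(\mu-t\nu-j\de_v\psi,\ \nu+j\de_z\psi).
\]
System \eqref{eq:pert}, together with the definition of $\nu$, is equivalent to $\Delta\psi=\omega_{\ne}$ and
\begin{equation}\label{eq:S}
\begin{cases}
\de_t\omega_{\ne}=-\beta^2\de_z\theta-\de_y\omega_0\,\de_z\psi-(V\cdot\nabla_{z,v}\omega_{\ne})_{\ne},\\
\de_t\theta_{\ne}=(1-\de_y\theta_0)\de_z\psi-(V\cdot\nabla_{z,v}\theta_{\ne})_{\ne},\\
\de_t\theta_0=-\nu\de_v\theta_0-\de_y(u^y\theta_{\ne})_0,\\
\de_t\mu=-\nu(1+\de_v\mu)-\de_y(u^yu^x_{\ne})_0,\\
\de_th=-\nu(1+\de_vh).
\end{cases}
\end{equation}
The choice $\nu=\mu/t$ gives the coordinates of \cite{BM}, also used in \cite{BBCZD}. We will satisfy this relation only approximately.

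\subsection{The linearized dynamics}
For $t\ge1$ let
\[
X=(X_1,X_2)=(\omega_{\ne},\,t\de_z\theta),\qquad M_b=\begin{pmatrix}0&-\beta^2\\ b&1\end{pmatrix},\qquad M=M_1 .
\]
The linearization of \eqref{eq:S} at the Couette flow is
\begin{equation}\label{eq:linC}
t\de_t\widehat X=M_{b_L}\widehat X,\qquad b_L=t^2k^2/\fp .
\end{equation}
The eigenvalues of $M$ are $\frac12\pm\sqrt{1/4-\beta^2}$. We fix an inner product on $\mathbb C^2$ such that $\Re\jap{MX,X}\le(a+\delta/2)|X|^2$, and use it in all norms of $X$.

\begin{lemma}\label{lem:lin}
For $k\ne0$, along the linearization at the Couette flow, $|\widehat u|^2+\beta^2|\widehat\theta|^2$ changes on $[0,t]$ by at most a factor $C(\jap\xi\jap t)^C$. Moreover, for $1\le t'\le t$,
\[
|\widehat X(t)|+t'\big|\widehat X(t)-(t/t')^M\widehat X(t')\big|\lesssim\jap\xi^C(t/t')^{a+\delta}|\widehat X(t')| .
\]
The exponents $C$ are absolute.
\end{lemma}

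\begin{proof}
The logarithmic derivative of $|\widehat\omega|^2/\fp+\beta^2|\widehat\theta|^2$ is at most $|\de_t\fp|/\fp$ in modulus. This gives the first claim, and it controls $\widehat X$ up to time $C_\delta\jap\xi$. After that time $b_L-1$ is small, so $t\de_t|\widehat X|\le(a+\delta)|\widehat X|$. The remaining bound follows from Duhamel's formula and $b_L-1=O(\jap\xi^3/t)$.
\end{proof}

We also linearize around other flows. Suppose that $(\bar U,\bar\rho,\bar P)$, with $\dv\bar U=0$, solves the first two equations of \eqref{eq:B} with right-hand sides $R$ and $R'$. Let $\bar D$ be its material derivative. For $w=(u,\theta)$, consider
\begin{equation}\label{eq:lin}
\bar Du+u\cdot\nabla\bar U+\nabla p+\beta^2\theta e_y=F,\qquad \bar D\theta+u\cdot\nabla\bar\rho=F',\qquad \dv u=0 .
\end{equation}
Since $\dv\bar Du=\dv(u\cdot\nabla\bar U)$, the first equation can be written
\begin{equation}\label{eq:nop}
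\bar Du=(2\QQ-1)(u\cdot\nabla\bar U)+\PP(F-\beta^2\theta e_y).
\end{equation}

\begin{lemma}\label{lem:jac}
Let the displacement $d$ solve $\bar Dd=d\cdot\nabla\bar U+u$, and let $\vartheta=\theta+d\cdot\nabla\bar\rho$. Then $\bar D\dv d=0$ and
\begin{equation}\label{eq:jac}
\bar D\vartheta=F'+d\cdot\nabla R',\qquad \bar D^2d+\nabla^2\bar P\,d+\nabla p=F+d\cdot\nabla R-\beta^2\vartheta e_y .
\end{equation}
\end{lemma}

\begin{proof}
The first claim follows by taking the divergence. For every function $f$ one has $\bar D(d\cdot\nabla f)=u\cdot\nabla f+d\cdot\nabla\bar Df$. Apply this to $f=\bar\rho$ and $f=\bar U$.
\end{proof}

This is the classical Jacobi equation of ideal flow \cite{FR,Arnold}. It is also used, around approximate solutions, in the recent blow-up construction \cite{ABC}.

\subsection{The nonlinear growth mechanism}
The following heuristic explains the exponents and is not used in the proofs. At time $t\approx T$, a wave of initial size $\eps$ is a stack of almost horizontal shear layers with thickness $1/T$ and vorticity $A=\eps T^a$. When $A\gg1$, a disturbance of horizontal frequency $k\lesssim T$ grows at the Kelvin--Helmholtz rate $Ak/T$. Because of the background shear, it had vertical frequency $\eta\approx kT$ at time zero. The worst case is $k\approx T$ and $\eta\approx T^2$, with final amplitude
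\[
\exp\big(-\lambda T^{2s}+c\,\eps T^{1+a}\big).
\]
The two terms balance when $\eps T^{2(s_*-s)}\approx1$.

For stability, the difficulty is that an Eulerian energy estimate gives the rate $A$ at all frequencies, whereas we need $A|\xi|/T^2$ for $|\xi|\le T^2$. The better rate is visible in \eqref{eq:jac}, where $\nabla\bar U$ does not appear. Passing from $u$ to $d$ loses powers of $T$ and $\xi$. We can afford this because, on each interval $[T,2T]$, we estimate only the distance to an approximate solution, and that distance is smaller than every power of $1/T$.

For instability, the growth rates vary along the wave and fill an interval, so the fastest modes are not separated from the others. Moreover, a mode that passes from one layer to the next at a rate comparable to $A$ would leave the wave long before time $2T$. We use a wave whose layers are logarithmically thinner than their spacing, which makes this exchange negligible. We then follow the average growth rate by a log-convexity argument in the spirit of \cite{AN}.

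\subsection{The two main propositions}
The state of a solution in a frame is
\[
Y=(t^{-a-\delta}X,\ \theta_0,\ t^\gamma\mu,\ h).
\]
The Hilbert norm $\|Y\|_{\lambda,\sigma}$ measures the first entry in $\|\cdot\|_{\lambda,\sigma}$ and the other three in $\|\cdot\|_{\lambda,\sigma+1}$.

\begin{proposition}\label{prop:step}
Let $s,\lambda_0,\lambda',\delta$ be as in Theorem \ref{thm:stab}. There are $\sigma\ge40$, $T_0$ and $\eps_*>0$ with the following property. Let $T\ge T_0$, $\varkappa=T^{-\delta/4}$ and $\lambda\in[\lambda',\lambda_0]$. Suppose that
\[
\eps_1:=\|Y(T)\|_{\lambda,\sigma}\le\eps_*,\qquad \eps_1T^{a+\delta}\le T^{2s-1-\delta}.
\]
Then the solution and the frame extend to $[T,2T]$, where
\[
\|Y\|_{\lambda-4\varkappa,\sigma}\le(1+CT^{-\gamma/2})\eps_1,\qquad \|V\|_{\lambda-4\varkappa,\sigma-20}\lesssim\eps_1T^{-1-\gamma}.
\]
\end{proposition}

\begin{proposition}\label{prop:growth}
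Let $s,\lambda,\alpha$ be as in Theorem \ref{thm:break}, let $\delta$ be small, and set $A=T^{a-\alpha}$. For every large $T$ there is a global smooth solution $(\bar u,\bar\theta)$ of \eqref{eq:pert} with the following properties.
\begin{itemize}
\item[(a)] Its datum has norm at most $T^{-\alpha+C\delta}$ in $\G^\lambda_s$, and $t\|\bar u^y\|_{L^\infty}\le1$.
\item[(b)] On $[0,2T]$, for every fixed $\de^m=\de_x^{m_1}(T^{-1}\de_y)^{m_2}$,
\begin{gather*}
|\de^m(\de_x\bar u,\de_x\bar\theta,\de_y\bar u^y)|\le1,\qquad |\de^m(\de_y\bar U^x,\de_y\bar\rho)|\le AT^{o(1)},\\
|\de_y\bar U^x|+|\de_y\bar\rho|\le CA\mathbf 1_{|y|\le2}+o(A).
\end{gather*}
\item[(c)] There is a real solution of \eqref{eq:lin}, with $F=F'=0$, such that $\|w(0)\|_{\G^\lambda_s}\le1$ and $\sup_{t\le2T}\|u(t)\|\ge\e^{cAT}$. Here $c>0$ is independent of $T$.
\end{itemize}
\end{proposition}

\section{Proof of the main theorems}\label{sec:proof}

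\subsection{Proof of Theorem \ref{thm:stab}}
Increase $T_0$ so that, over $T=2^nT_0$, the sum of the losses $4\varkappa$ is at most $(\lambda_0-\lambda')/2$ and the product of the factors $1+CT^{-\gamma/2}$ is at most $2$. On $[0,T_0]$ take $h=0$. For small $\eps$, the local theory gives a bound $C_1\eps$ at radius $(\lambda_0+\lambda')/2$ on this interval, and in particular for $Y(T_0)$.

For $T\in J$, $T\ge T_0$, and small $\eps$,
\[
2C_1\eps\,T^{1+a-2s+2\delta}\le2C_1\min\{T^{-\delta},\eps T^2\}\le1 .
\]
So Proposition \ref{prop:step} can be iterated until $J$ is covered. With the elliptic estimate \eqref{eq:lossy} below, we obtain on $J$, in the norm $\|\cdot\|_{\lambda',\sigma-20}$ and hence in every $H^n_{z,v}$,
\begin{equation}\label{eq:all}
\|(h,\theta_0)\|+\jap t^{\gamma-1}\|\omega\|+\jap t^\gamma\|(\mu,u_{\ne},\theta_{\ne})\|+\jap t^{1+\gamma}\|(\psi,V)\|\lesssim\eps .
\end{equation}
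This proves \eqref{eq:gev} and \eqref{eq:rates}. Since $\nu$ is the average of the second component of $V$, \eqref{eq:S} shows that $\de_t(h,\theta_0)=O(\eps t^{-1-\gamma})$. This gives the convergence of $u_0^x$ and $\theta_0$.

Let $\beta>1/2$ and $b=j^{-2}(1-\de_y\theta_0)$. By \eqref{eq:S}, \eqref{eq:all} and \eqref{eq:lossy},
\[
t\de_tX=M_bX+O(\eps t^{2\delta}),\qquad \de_tb=O(\eps t^{-1-\gamma})\qquad\text{in }L^2\cap L^\infty .
\]
To estimate $X(t)$, freeze $b$ at time $t$, which produces an error of the same size on $[1,t]$. The eigenvalues of $M_{b(t,v)}$ have real part $1/2$ and are uniformly separated. Duhamel's formula, pointwise in $(z,v)$, gives $\|X\|_{L^2\cap L^\infty}\lesssim\eps t^{1/2}$. The bounds for the velocity follow from \eqref{eq:lossy}, $u^y=\de_z\psi$ and $u^x_{\ne}=jt\de_z\psi-j\de_v\psi$. \qed

\subsection{Proof of Theorem \ref{thm:break}}
We expand to high order around the solution of Proposition \ref{prop:growth}, following Grenier \cite{Grenier}. His argument compares the growth rate with a sharp bound on the propagator. We have no such bound, and we replace it by a choice of stopping time. As in \cite{BGS,Lin}, high norms are controlled by a low norm because the flow stretches slowly.

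Let $r=1/\delta$ and $\fd=(T^{-1-\delta}\de_x,\,T^{-1-2\delta}\de_y)$. For $n\ge1$ and $w=(u,\theta)$, set
\[
\|w\|_{(n)}=\|u\|_{L^r}+T^{-1-\delta}\sum_{|m|<n}\|\fd^m\omega\|_{L^r}+A^{-1/2}\sum_{|m|\le n}\|\fd^m\theta\|_{L^r},\qquad [w]=\|u^y\|_{L^r(|y|\le2)} .
\]
By the Calder\'on--Zygmund inequality, $\|w\|_{(n)}$ controls $\|\fd^mu\|_{L^r}$ for $|m|\le n$.

\begin{lemma}\label{lem:Lr}
There is $C_0$, independent of $n$ and $T$, such that solutions of \eqref{eq:lin} with $\dv F=0$ satisfy on $[0,2T]$
\begin{equation}\label{eq:Lr}
\ddt\|w\|_{(n)}\le C_0A[w]+o(A)\|w\|_{(n)}+\|(F,F')\|_{(n)} .
\end{equation}
The same holds for $\|u\|+A^{-1/2}\|\theta\|$, with $L^2$ in place of $L^r$.
\end{lemma}

\begin{proof}
The projection $\QQ$ is bounded on $L^r$. By \eqref{eq:nop} and (b), $\|u\|_{L^r}$ satisfies the stated bound. Next, apply $\fd^m$ to the equation for $\theta$ and to
\[
\bar D\omega=-u\cdot\nabla\bar\omega-\beta^2\de_x\theta+\nabla^\perp\cdot F .
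\]
The commutators with $\bar D$ have coefficients $T^{1+\delta}\fd^{m'}\bar U^x$ and $T^{1+2\delta}\fd^{m'}\bar u^y$, with $|m'|\ge1$. By (b), these are $O(AT^{-\delta+o(1)}+T^\delta)=o(A)$. The term $u\cdot\nabla\bar\omega$ contributes $AT^{-\delta+o(1)}\|w\|_{(n)}$. The terms $\de_x\theta$ and $u\cdot\nabla\bar\rho$ contribute $A^{1/2}T^{o(1)}\|w\|_{(n)}$.
\end{proof}

The nonlinearity is $\mathcal Q(w,w')=-(\PP(u\cdot\nabla u'),\,u\cdot\nabla\theta')$. Sobolev's inequality gives $\|f\|_{L^\infty}\lesssim T^{(2+3\delta)\delta}\sum_{|m|\le1}\|\fd^mf\|_{L^r}$. Hence, for large $T$,
\[
\|\mathcal Q(w,w')\|_{(n)}\le B\|w\|_{(n+1)}\|w'\|_{(n+1)},\qquad B=T^{1+6\delta}.
\]
Our target amplitude is $\varrho=AT^{-1-7\delta}$, for which $B\varrho=AT^{-\delta}$.

\smallskip\noindent\emph{The expansion.}
Let $w_1$ and $c$ be given by (c). The $L^2$ version of Lemma \ref{lem:Lr} and H\"older's inequality show that $[w_1]\ge\e^{cAT/2}$ at some time in $[0,2T]$. Let $\Gamma=c/8$, and fix $N$ with $(N+1)\Gamma\ge C_0+3$. For $2\le n\le N$, let $w_n$ solve \eqref{eq:lin} with zero datum and source $\sum_{0<m<n}\mathcal Q(w_m,w_{n-m})$. Define
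\[
\Theta(t)=\max_{1\le n\le N}\big(\varrho^{-1}\|w_n(t)\|_{(N+3-n)}\big)^{1/n}.
\]
Let $t_*$ maximize $\e^{-\Gamma At}\Theta(t)$ on $[0,2T]$, and let $\Theta_*=\Theta(t_*)$. Then
\begin{equation}\label{eq:record}
\Theta_*\ge\e^{cAT/4},\qquad \Theta(t)\le\Theta_*\e^{-\Gamma A(t_*-t)}\quad\text{for }t\le t_* .
\end{equation}
Induction on $n$ in \eqref{eq:Lr} gives $\Theta(t)\le T^C\e^{(C_0+1)At}$. Therefore $t_*\gtrsim T$.

Choose $n$ attaining the maximum in $\Theta_*$, and integrate \eqref{eq:Lr} for $w_n$ over $[t_*-2/(\Gamma A),t_*]$. By \eqref{eq:record}, the norm of $w_n$ increases by at least $\frac12\varrho\Theta_*^n$ on this interval, while the last two terms of \eqref{eq:Lr} contribute $o(1)\varrho\Theta_*^n$. So the interval contains a time $t_\sharp$ with $[w_n(t_\sharp)]\gtrsim\varrho\Theta_*^n$.

The coefficients of a polynomial of degree $N$ are fixed linear combinations of its values at $N+1$ points of $[-1,1]$. Hence there is $\varpi\in[-1,1]$ such that
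\[
w^{app}=\sum_{m=1}^N(\varpi/\Theta_*)^mw_m\qquad\text{satisfies}\qquad [w^{app}(t_\sharp)]\gtrsim\varrho .
\]

\smallskip\noindent\emph{The remainder.}
On $[0,t_*]$ we have $\|w^{app}\|_{(3)}\le N\varrho$. The residual of $w^{app}$ consists of the terms $\mathcal Q(w_m,w_{m'})$ with $m+m'>N$. Let $(\bar u,\bar\theta)+w^{app}+w^{rem}$ be the solution of \eqref{eq:pert} with $w^{rem}(0)=0$. Repeat the proof of Lemma \ref{lem:Lr} with $n=2$, now transporting by the full velocity, so that no derivative of $w^{rem}$ is lost. By \eqref{eq:record}, as long as $\|w^{rem}\|_{(2)}\le\varrho$,
\[
\ddt\|w^{rem}\|_{(2)}\le(C_0+2)A\|w^{rem}\|_{(2)}+N^2B\varrho^2\e^{-(N+1)\Gamma A(t_*-t)} .
\]
The choice of $N$ gives $\|w^{rem}\|_{(2)}\lesssim B\varrho^2/A=T^{-\delta}\varrho$ on $[0,t_*]$. This norm controls first derivatives in $L^\infty$, so the solution is smooth there.

By (a), the vertical velocity of this solution at time $t_\sharp$ has $L^\infty$ norm $\gtrsim\varrho=T^{a-\alpha-1-7\delta}$. Its datum has norm at most $T^{-\alpha+C\delta}+\e^{-cAT/4}$. Since $\delta$ is arbitrarily small, the theorem follows. \qed

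\subsection{Proof of Theorem \ref{thm:main}}
For small $\eps$, \eqref{eq:rates} implies \eqref{eq:crit} on $J$. This gives (i), where $s=1$ follows by embedding, and the lower bound in (ii).

If $1/2<s<s_*$, then $2(s_*-s)<a$. Take $\alpha<2(s_*-s)$ and apply Theorem \ref{thm:break} with small $\delta$ and $T=\eps^{-1/(\alpha-\delta)}$. Then $t_\sharp\|u^y(t_\sharp)\|_{L^\infty}\gtrsim T^{a-\alpha-\delta}\to\infty$, so $T_{s,\lambda}(\eps)\le2T$ for small $\eps$. Finally let $\delta\to0$ and $\alpha\to2(s_*-s)$. \qed

\section{Weights and elliptic estimates}\label{sec:weights}

\subsection{Products and commutators}
A positive multiplier $W$ is \emph{$(\lambda,n)$-admissible} if
\[
W(\xi)\lesssim\jap{\xi-\xi'}^n\e^{\lambda\jap{\xi-\xi'}^s}W(\xi').
\]
In that case Young's inequality gives
\begin{equation}\label{eq:prod}
\|W(gf)\|\lesssim\|g\|_{\lambda,n+2}\|Wf\| .
\end{equation}
We also need two standard Gevrey estimates (compare \cite{LO,BM}).

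\begin{lemma}\label{lem:comm}
Let $0<s<1$ and $W_\lambda=\e^{\lambda\jap\xi^s}$. There is $c_s<1$ such that, for real $V$ and $f$,
\begin{equation}\label{eq:comm}
|\jap{W_\lambda(V\cdot\nabla_{z,v}f),W_\lambda f}|\lesssim\|V\|_{c_s\lambda}\|f\|^2_{\lambda,s/2}+\|V\|_\lambda\|f\|_{c_s\lambda}\|f\|_\lambda .
\end{equation}
If $W/W_\lambda$ is $(\lambda'',n)$-admissible with $\lambda''/\lambda$ small enough, then
\begin{equation}\label{eq:tame}
\|W(fg)\|\lesssim\|Wf\|\|g\|_{c_s\lambda}+\|f\|_{c_s\lambda}\|Wg\| .
\end{equation}
\end{lemma}

\begin{proof}
After an integration by parts, \eqref{eq:comm} reduces to the commutator, whose symbol is bounded by $|W_\lambda(\xi)-W_\lambda(\xi')||\xi'|$. If $|\xi-\xi'|\le|\xi'|/2$, then
\[
|\jap\xi^s-\jap{\xi'}^s|\le s|\xi-\xi'|\jap{\xi'/2}^{s-1}\le s|\xi-\xi'|^s,
\]
and this region gives the first term. Otherwise, concavity gives
\[
(|\xi-\xi'|+|\xi'|)^s\le|\xi-\xi'|^s+c'|\xi'|^s,\qquad c'=(3/2)^s-(1/2)^s<1 .
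\]
This gives the second term, and also \eqref{eq:tame}. Any $c_s\in(\max\{s,c'\},1)$ absorbs the remaining factors.
\end{proof}

\subsection{The main weight}
Let $t\in[T,2T]$, $\varkappa=T^{-\delta/4}$ and $\delta<2s-1$. With $\bar\eta=\min\{|\eta|,T^2\}$ and $\Phi(x)=(T^{-1}+\dist(x,\ZZ))^{-1}$, define
\begin{equation}\label{eq:W}
\Lambda=\frac{1+\varkappa^2\jap\xi^s}T+\frac{\bar\eta}{t^2}\,\Phi\Big(\frac{\bar\eta}t\Big),\qquad W=\exp\Big((\lambda-3\varkappa)\jap\xi^s-C_*\int_T^t\Lambda\Big).
\end{equation}
The constant $C_*$ is fixed in Section \ref{sec:lag}. The last term of $\Lambda$ accounts for the critical times $t=\eta/k$. Unlike the weights of \cite{BM,BBCZD}, it does not depend on $k$.

\begin{lemma}\label{lem:W}
For large $T$, and with absolute constants,
\begin{equation}\label{eq:Lam}
|k|\fp^{-1/2}\lesssim\Lambda,\qquad |\de_t\Lambda|\lesssim\Lambda^2,\qquad \Lambda(\xi)\lesssim\jap{\xi-\xi'}\Lambda(\xi').
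\end{equation}
Moreover, $W/W_{\lambda-3\varkappa}$ is $(\varkappa,4C_*)$-admissible uniformly in $T$, and $T^{-C}W_{\lambda-4\varkappa}\le W\le W_{\lambda-3\varkappa}$.
\end{lemma}

\begin{proof}
Let $k\ne0$. If $|\eta|\ge T^2$, then $\Lambda\ge1$. If $|\eta|\le|k|t/2$, then $|k|\fp^{-1/2}\le2/T$. In the remaining case, $|k|\le2\bar\eta/t$ and $\fp^{1/2}\gtrsim t/\Phi(\bar\eta/t)$. This proves the first bound. The other two follow from $|\Phi'|\le\Phi^2$, $\Phi\le T$ and $\Phi(x)\le(1+T|x-x'|)\Phi(x')$.

The last term of $\Lambda$ integrates in time to $m(\eta)=\int_{\bar\eta/t}^{\bar\eta/T}\Phi$. The integral of $\Phi$ over an interval of length $l/T$ is at most $2\log(1+l)+C(l/T)\log T$. For $l\le T^2$ we have $l/T\le T^{1-2s}l^s\le T^{-\delta}l^s$. Therefore
\[
|m(\eta)-m(\eta')|\le4\log(1+|\bar\eta-\bar\eta'|)+\varkappa^2|\eta-\eta'|^s .
\]
This gives the admissibility and, with $\eta'=0$, the lower bound on $W$.
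\end{proof}

\subsection{Elliptic estimates}

\begin{lemma}\label{lem:ell}
Let $W$ be any $(\lambda,n)$-admissible multiplier, and let $\|j-1\|_{\lambda,n+3}$ be small in terms of the admissibility constants. For $G=G_{\ne}$ and any vector field $F$,
\begin{gather}
\|W\nabla\Delta^{-1}G\|\lesssim\|W\fp^{-1/2}(j^{-1}G)\|,\qquad \|W\QQ F\|\lesssim\|WF\|,\label{eq:E1}\\
\|W\fp\,\Delta^{-1}G\|\lesssim\|WG\|,\label{eq:E2}
\end{gather}
with absolute constants.
\end{lemma}

\begin{proof}
Let $\de_L=\de_v-t\de_z$ and $\nabla_L=(\de_z,\de_L)$. Then
\[
j^{-1}\Delta=\nabla_L\cdot\diag(j^{-1},j)\nabla_L,\qquad j^{-1}\dv F=\nabla_L\cdot(j^{-1}F^x,F^y).
\]
A Neumann series for $\nabla_L\Delta^{-1}G$, which converges by \eqref{eq:prod}, gives \eqref{eq:E1}. The zero mode of $\QQ F$ is explicit. For \eqref{eq:E2}, use $\Delta=-\fp+(j^2-1)\de_L^2+j\de_vj\,\de_L$ in the same way.
\end{proof}

For $k\ne0$ we have $\fp\gtrsim\jap t^2\jap\xi^{-2}$. So \eqref{eq:E2}, followed by the expansion of $\Delta\psi=\omega_{\ne}$ in powers of $t$, gives for $t\ge1$ and small $\|j-1\|_{\lambda,\sigma}$
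\begin{equation}\label{eq:lossy}
t^2\|\psi\|_{\lambda,\sigma-5}+t\,\|t^2\de_z^2\psi-j^{-2}\omega_{\ne}\|_{\lambda,\sigma-7}\lesssim\|\omega_{\ne}\|_{\lambda,\sigma}.
\end{equation}
In our frames $t\de_tj$ will be bounded. Then $[t\de_t,\Delta]$ is a second order operator with coefficients $O(t^2)$. Hence both quantities on the left of \eqref{eq:lossy} can be differentiated by $t\de_t$, at the cost of seven more derivatives, if $t\de_t\omega_{\ne}$ is added on the right.

We also have $\fp\gtrsim\jap\xi^2\jap t^{-2}$ for $k\ne0$, and $(\dv F)_0=j\de_vF_0^y$. So \eqref{eq:E1} implies
\begin{equation}\label{eq:gain}
\|\QQ F\|_\lambda\lesssim\jap t\,\|(F,\dv F)\|_{\lambda,-1}.
\end{equation}

\section{Bounds on a dyadic time interval}\label{sec:step}

We prove Proposition \ref{prop:step}. The constants are chosen in the following order: first $C_*$, depending only on $\beta$; then $\sigma=4C_*+40$; then $\eps_*$ and $T_0$. We write $\fe$ for any quantity bounded by $\eps_1T^C\e^{-1/\varkappa}$.

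\subsection{The approximate solution}
With $\nu=\mu/t$, system \eqref{eq:S} takes the form
\[
t\de_tY=\mathcal M(Y)Y+\mathcal N(t,Y),\qquad \mathcal M=\diag(M_b-a-\delta,\ 0,\ \gamma-1,\ 0),
\]
where $b=j^{-2}(1-j\de_v\theta_0)$. Let $\|Y\|_{\lambda,\sigma}$ be small. Since $\|\cdot\|_{\lambda,\sigma}$ is an algebra norm, our choice of inner product gives $\jap{\mathcal M(Y)Y,Y}_{\lambda,\sigma}\le0$. We claim that
\begin{equation}\label{eq:N}
\|\mathcal N(t,Y)\|_{\lambda,\sigma-10}\lesssim t^{-\gamma}\|Y\|_{\lambda,\sigma}.
\end{equation}
Indeed, by \eqref{eq:lossy}, the quantities $t\psi$, $tV$, $\mu$, $u_{\ne}$ and $\theta_{\ne}$ are $O(t^{-\gamma}\|Y\|_{\lambda,\sigma})$. This bounds the transport terms, the term containing $\de_y\omega_0$, and $t\de_th$. The fluxes $t(u^y\theta_{\ne})_0$ and $t(u^yu^x_{\ne})_0$ are $O(t^{-2\gamma}\|Y\|_{\lambda,\sigma}^2)$. The only other term is $(1-\de_y\theta_0)(t^2\de_z^2\psi-j^{-2}X_1)$, which gains $t^{-1}$ by \eqref{eq:lossy}.

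Let $K=\varkappa^{-2/s}$, so that $K^{10}\le T^{10\delta}\le T^{\gamma/2}$. Define $\bar Y$ by
\[
t\de_t\bar Y=\mathcal M(\bar Y)\bar Y+\Pi_K\mathcal N(t,\bar Y),\qquad \bar Y(T)=Y(T).
\]
This is a locally Lipschitz ordinary differential equation for the norm $\|\cdot\|_{\lambda,\sigma}$. By \eqref{eq:N}, its solution exists on $[T,2T]$, and
\begin{equation}\label{eq:Ybar}
\|\bar Y\|_{\lambda,\sigma}\le(1+CT^{-\gamma/2})\eps_1,\qquad \|t\de_t\bar Y\|_{\lambda,\sigma-10}\lesssim\eps_1 .
\end{equation}

The last entry of $\bar Y$ defines the frame on $[T,2T]$, for both the approximate and the true solution. The other entries define a divergence-free field $\bar U$ and a density $\bar\rho$. The neglected term satisfies
\[
\|(1-\Pi_K)\mathcal N\|_{\lambda-\varkappa,\sigma-10}\lesssim\eps_1\e^{-\varkappa K^s}=\eps_1\e^{-1/\varkappa}.
\]
For the same reason, $\bar\mu-t\nu=j(1-\Pi_K)(\bar\mu/j)$ and its time derivative have size $\fe$ at radius $\lambda-\varkappa$. Thus the first four equations of \eqref{eq:S} hold up to errors $\fe$.

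Define $\bar P=\bar P_0+\bar p$ by
\[
\bar p=-\de_x^{-1}(\bar D\bar U^x)_{\ne},\qquad \de_y\bar P_0=-(\bar D\bar U^y+\beta^2\bar\rho)_0 .
\]
Then $R^x$ is the error in the equation for $\mu$, and $R^y$ is $\de_x^{-1}$ of the error in the equation for $\omega_{\ne}$. Use \eqref{eq:Ybar}, the formula $t\de_th=-\Pi_K(\bar\mu/j)$, and \eqref{eq:lossy} with its time derivative. In the norm $\|\cdot\|_*=\|\cdot\|_{\lambda-\varkappa,\sigma-20}$ we obtain
\begin{gather}
\sum_{m\le2}\|(t\de_t)^m(j-1)\|_*+\|\de_y^2\bar P_0-\beta^2\|_*\lesssim\eps_1,\qquad \|(R,R')\|_*\le\fe,\label{eq:c1}\\
\|\nabla(\bar u,\bar\theta)\|_*+T^2\|(\bar V,t\de_t\bar V,\bar p)\|_*\lesssim\eps_1T^{1-\gamma}\le T^{2s-1-\delta}.\label{eq:c2}
\end{gather}

For the rest of this section, $w=(u,\theta)$ is the difference between the true and the approximate solution. It vanishes at time $T$ and solves \eqref{eq:lin} with
\[
F=-R-u\cdot\nabla u,\qquad F'=-R'-u\cdot\nabla\theta .
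\]
Let $d$ be its displacement with $d(T)=0$. We work under the bootstrap hypothesis
\begin{equation}\label{eq:boot}
\|w(t)\|_{\lambda-4\varkappa}\le\e^{-1/(2\varkappa)} .
\end{equation}

\subsection{The Eulerian estimate}
For a solution of \eqref{eq:lin} with $F=F'=0$ and a variable radius $\lambda(t)$, formulas \eqref{eq:nop}, \eqref{eq:prod}, \eqref{eq:comm} and \eqref{eq:E1} give
\begin{multline}\label{eq:euler}
\Big|\frac12\ddt\|w\|^2_{\lambda(t)}-\dot\lambda\|w\|^2_{\lambda(t),s/2}\Big|\\
\lesssim\|\bar V\|_{\lambda(t)}\|w\|^2_{\lambda(t),s/2}+\big(1+\|\nabla(\bar u,\bar\theta)\|_{\lambda(t),2}\big)\|w\|^2_{\lambda(t)} .
\end{multline}
Here take $\lambda(t)=\lambda-\varkappa t/T$. The errors $R,R'$ add $\fe\|w\|_{\lambda(t)}$ to the right-hand side.

For the nonlinear terms, write $\PP=1-\QQ$ and $u\cdot\nabla=(u^x-tju^y,ju^y)\cdot\nabla_{z,v}$. We estimate the transport by \eqref{eq:comm}. We estimate $\QQ(u\cdot\nabla u)$ by \eqref{eq:gain} and \eqref{eq:tame}, since $\dv(u\cdot\nabla u)$ is quadratic in $\nabla u$. By \eqref{eq:boot}, these terms add at most $T^C\e^{-1/(2\varkappa)}\|w\|^2_{\lambda(t),s/2}$.

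All terms containing $\|w\|_{\lambda(t),s/2}$ are absorbed, because $-\dot\lambda=\varkappa/T\gg T^{-1-\gamma}$. The equation for $d$ is treated in the same way. By \eqref{eq:c2} and Gr\"onwall's lemma,
\[
\|(w,d)\|_{\lambda-2\varkappa}\le\eps_1\exp(CT^{2s-\delta}).
\]
If $\jap\xi\ge T^2$, then $\varkappa\jap\xi^s\ge T^{2s-\delta/4}$. Hence, with $W$ from \eqref{eq:W} and for every fixed $n$,
\begin{equation}\label{eq:high}
\|\jap\xi^n(1-\Pi_{T^2})Wf\|\le\fe
\end{equation}
for $f=(w,d)$. The same holds for linear first order differential expressions in $(w,d)$ whose coefficients are built from $t$ and the quantities in \eqref{eq:c1}--\eqref{eq:c2}.

\subsection{The Lagrangian estimate}\label{sec:lag}
Write $d=\nabla^\perp\phi$ and set
\[
g=\nabla\phi,\qquad g_1=\nabla\de_t\phi,\qquad g_2=\nabla\de_t^2\phi .
\]
By \eqref{eq:der},
\begin{equation}\label{eq:gs}
\de_tg=g_1+Sg,\qquad \de_tg_1=g_2+Sg_1,\qquad \de_t^2g=g_2+2Sg_1+S'g,
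\end{equation}
where
\[
Sg=(0,\ -jg^x+j^{-1}\de_tj\,g^y),\qquad S'g=(0,\ -2\de_tj\,g^x+j^{-1}\de_t^2j\,g^y).
\]
The equation $\bar Dd=d\cdot\nabla\bar U+u$ and the definition of $\vartheta$ express $(g,g_1,\vartheta)$ in terms of $(w,d)$, and conversely, with the loss of one derivative and a power of $T$. In particular, \eqref{eq:high} applies to $g$, $g_1$, $\vartheta$ and $\de_tg$.

The cancellation we need is the identity
\[
\nabla^\perp\cdot(\nabla^2\bar p\,\nabla^\perp\phi)=\bar p_{xx}\phi_{yy}-2\bar p_{xy}\phi_{xy}+\bar p_{yy}\phi_{xx}=\de_x\{\bar p,g^y\}-\de_y\{\bar p,g^x\}.
\]
Each term on the right contains a bracket, which costs no power of $t$ by \eqref{eq:der}, and one horizontal derivative. The mean pressure contributes $\de_x(\de_y^2\bar P_0\,g^x)$. Let $\tilde F=F+d\cdot\nabla R-\beta^2\vartheta e_y$. Taking the curl of \eqref{eq:jac} and using that $g_2$ is a gradient, we find
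\begin{equation}\label{eq:g2}
g_2=\QQ\Big[-(\bar D^2g-g_2)-\big(\{\bar p,g^y\}+\de_y^2\bar P_0\,g^x,\ 0\big)+\big(0,\ \{\bar p,g^x\}\big)+(\tilde F^y,-\tilde F^x)\Big],
\end{equation}
where
\[
\bar D^2g-g_2=2Sg_1+S'g+2\bar V\cdot\nabla_{z,v}\de_tg+\de_t\bar V\cdot\nabla_{z,v}g+(\bar V\cdot\nabla_{z,v})^2g .
\]

Let $|f|_r=\|\Lambda^rWf\|$ for $|r|\le2$. By Lemma \ref{lem:W}, these weights are $(\lambda-\varkappa,4C_*+2)$-admissible. For small $\eps_*$, multiplication by $j^{\pm1}$ has norm at most $2$ for each of them, and Lemma \ref{lem:ell} applies. So \eqref{eq:Lam} gives, with constants independent of $C_*$,
\begin{equation}\label{eq:rules}
T^{-1}|f|_r\le|f|_{r+1},\qquad |\QQ(f,0)|_r\lesssim|f|_{r+1},\qquad |G^x|_r\lesssim|G|_{r+1}\ \text{ if $G$ is a gradient}.
\end{equation}
In addition,
\begin{equation}\label{eq:key}
T^{2s-3-\delta}\jap\xi\le T^{-1-\delta}\jap\xi^s\le T^{-\delta/2}\Lambda\qquad\text{for }\jap\xi\le T^2 .
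\end{equation}
By \eqref{eq:c2}, \eqref{eq:high} and \eqref{eq:key}, each of the operators $\bar V\cdot\nabla_{z,v}$, $t\de_t\bar V\cdot\nabla_{z,v}$ and $\{\bar p,\cdot\}$ costs one power of $\Lambda$, up to an error $\fe$. Likewise $(\bar V\cdot\nabla_{z,v})^2$ costs two. The factor $T^{-\delta/2}$ absorbs the constants in \eqref{eq:prod}. By \eqref{eq:c1} and \eqref{eq:rules}, $S$ costs one power of $\Lambda$ on gradients, and $S'$ costs two.

Define
\[
E^2=|g_1|_0^2+|g|_1^2+T^2|\vartheta|_0^2,\qquad G^2=|g_1|_{1/2}^2+|g|_{3/2}^2+T^2|\vartheta|_{1/2}^2 .
\]
Splitting frequencies at $T^2$ and using \eqref{eq:high}, we have for every fixed $n$
\begin{equation}\label{eq:back}
\|\jap\xi^nW(w,d)\|\le T^CE+\fe .
\end{equation}
By \eqref{eq:tame}, \eqref{eq:c1} and \eqref{eq:boot}, the terms $F$, $F'$, $d\cdot\nabla R$ and $d\cdot\nabla R'$ are therefore bounded in $|\cdot|_{-1/2}$ by a quantity of the form $\mathfrak r=\fe+T^C\e^{-1/(2\varkappa)}E$.

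In \eqref{eq:g2}, the second term costs one power of $\Lambda$ through $\QQ(\cdot,0)$ and one through the bracket or through $g^x$. The third costs one through the bracket and one through $g^x$. Consequently
\[
|\de_tg_1|_{-1/2}+|\de_tg|_{1/2}+T|\de_t\vartheta|_{-1/2}\le C_\beta G+\mathfrak r,
\]
where $C_\beta$ depends only on $\beta$. Since $\de_tW=-C_*\Lambda W$ and $|\de_t\Lambda|\lesssim\Lambda^2$, after enlarging $C_\beta$ we get
\[
\frac12\ddt E^2+C_*G^2\le C_\beta G^2+\mathfrak r\,G .
\]
Fix $C_*=C_\beta+1$. Then $\ddt E^2\le\mathfrak r^2$, and $E(T)=0$ gives $E\le\fe$.

By \eqref{eq:back} and Lemma \ref{lem:W}, $\|w\|_{\lambda-4\varkappa,\sigma+2}\le\fe$. This improves \eqref{eq:boot} for large $T_0$, so the solution exists on $[T,2T]$. Its state and its field $V$ differ from $\bar Y$ and $\bar V$ by $\fe$. Proposition \ref{prop:step} now follows from \eqref{eq:Ybar} and \eqref{eq:c2}. \qed

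\section{The primary wave}\label{sec:wave}

We turn to Proposition \ref{prop:growth}. Fix $s_*<s_1<s_2<1$. From now on, $\|\cdot\|_{\lambda,\sigma}$ refers to the index $s_1$. We use Theorem \ref{thm:stab} with this index, with $\lambda_0=2$ and $\lambda'=1$, and with $\delta$ so small that $J=[0,\infty)$. A \emph{bump} is a compactly supported function on $\RR$ whose Fourier transform is $O(\exp(-c|\eta|^{s_2}))$ for some $c>0$.

Choose $1<c_1<c_2<c_3<1/s_1$, and set
\[
Z=(\log T)^{c_1},\qquad \ell=(\log T)^{-c_2},\qquad L=\ell/T,\qquad \hbar=\ell/T^2 .
\]
Let $S_T(z)$ be the part with $0<|k|\le(\log T)^{c_3}$ of the Fourier series of $\sum_n\sech^2((z-2\pi n)/\ell)$. The Fourier coefficients are $O(\ell\e^{-\ell|k|})$. Hence, for every $n$,
\begin{equation}\label{eq:ST}
S_T(\ell\zeta)=\sech^2\zeta+O(\ell)\qquad\text{in }C^n(|\zeta|\le\pi/\ell).
\end{equation}
Let $\fg(v)$ be a bump supported in $(-1,1)$ with $0\le\fg\le\fg(0)=1$. Since $c_3s_1<1$, we have $\|\fg S_T\|_3\le T^{o(1)}$. Waves made of thin shear layers also occur in \cite{ABC}, for a different purpose.

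\begin{lemma}\label{lem:wave}
Let $t_1=T^{3\delta}$. There is a global solution $(\bar u,\bar\theta)$ with datum of size $\eps_T\le T^{-\alpha+C\delta}$ in $\G^2_{s_1}$ such that, in the frame of Theorem \ref{thm:stab} and in every $H^n_{z,v}$,
\begin{equation}\label{eq:Xbar}
\bar X=A\,\Xi(t)\,\fg(v)S_T(z)+O(AT^{-\delta}),\qquad t_1\le t\le2T .
\end{equation}
Here $\Xi(t)\in\RR^2$, $\Xi_1(T)=1$ and $|\Xi|+|t\de_t\Xi|\lesssim1$. For $t\ge T$, \eqref{eq:Xbar} may be differentiated once by $t\de_t$.
\end{lemma}

\begin{proof}
Let $\mathbf m^\top$ be the first row of $(T/t_1)^M$, and let $|\mathbf m|$ be its Euclidean length. The second row is $-\beta^{-2}\mathbf m^\top M$, so $|\mathbf m|\approx\|(T/t_1)^M\|\ge(T/t_1)^a$. Put
\[
\Xi(t)=(t/t_1)^M\mathbf m/|\mathbf m|^2 .
\]
Then $\Xi_1(T)=1$, $|\Xi(T)|\lesssim1$ and $|\Xi(t_1)|\lesssim(T/t_1)^{-a}$. The eigenvalues of $M$ have positive real part, so $\Xi(t)=(t/T)^M\Xi(T)$ is bounded for $t\le2T$.

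Let $X^L$ solve \eqref{eq:linC} with $X^L(t_1)=A\,\Xi(t_1)\fg S_T$. As datum we take the velocity and density of this linear solution at time zero, with zero averages in $x$. By Lemma \ref{lem:lin}, its size is $\eps_T\le T^{-\alpha+o(1)}t_1^C$, and
\[
X^L=A\,\Xi\,\fg S_T+O(At_1^{-1}T^{\delta+o(1)})\qquad\text{on }[t_1,2T].
\]
By \eqref{eq:S} and \eqref{eq:all}, the nonlinear solution satisfies \eqref{eq:linC} with an error $O(\eps_T^2t^{a+\delta})$ in every $H^n$, and $\bar X(1)-X^L(1)=O(\eps_T^2)$. Lemma \ref{lem:lin} and Duhamel's formula give
\[
\bar X-X^L=O(\eps_T^2T^{a+2\delta})=O(AT^{-\alpha+C\delta}).
\]
This proves \eqref{eq:Xbar}. For $t\ge T$, the same equation gives $t\de_t\bar X=M\bar X+O(AT^{-\delta})$, which is the last claim.
\end{proof}

Part (a) of Proposition \ref{prop:growth} and the first bound in (b) follow from \eqref{eq:all}. By \eqref{eq:der} and \eqref{eq:all}, for $t\ge1$,
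\[
\de_y\bar U^x=-\bar X_1+O(1),\qquad \de_y\bar\rho=-j\bar X_2+O(1)\qquad\text{in every }W^{n,\infty}_{z,v},
\]
and both are $O(1)$ for $t\le t_1$. So the rest of (b) follows from \eqref{eq:Xbar}.

For $t\in[T,2T]$ and $|z|\le\pi$, \eqref{eq:all}, \eqref{eq:lossy} and \eqref{eq:ST} also give
\begin{gather}
|\de_y\bar U^x|+L|\de_y\bar\omega|\le CA\sech^2(z/\ell)+o(A),\label{eq:layer}\\
\|(\bar\mu,\bar u_{\ne},\bar\theta_{\ne},T\bar V)\|_{W^{n,\infty}_{z,v}}\le AT^{-1+C\delta},\qquad \bar u^x_{\ne}=(jt)^{-1}\de_z^{-1}\bar X_1+O(AT^{-2+C\delta}).\label{eq:small}
\end{gather}
The last formula holds in every $W^{n,\infty}_{z,v}$ and may be differentiated by $t\de_t$.

\section{Growth of Kelvin--Helmholtz modes}\label{sec:KH}

In this section, $w$ solves \eqref{eq:lin} with $F=F'=0$ around the wave of Lemma \ref{lem:wave}.

\begin{proposition}\label{prop:window}
There is a real solution with $\theta(T)=0$, $\|u(T)\|\le1$ and $\|u(T)\|_1\le\exp(T^{2s_1+o(1)})$, such that $\sup_{T\le t\le2T}\|u(t)\|\ge\e^{cAT}$. Here $c>0$ is independent of $T$.
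\end{proposition}

We work with complex solutions on $I=[T,(1+\tau)T]$, and with scaled frequencies in $\cK=\{\kappa_1^{-1}\le|\kappa|\le\kappa_1\}$. We first choose $\kappa_1$ large, then $\tau$ small, then $T$ large. Constants $C$ may depend on $\kappa_1$, but not on $\tau$.

\subsection{The Rayleigh operator}
Let $\Delta_\kappa=\de_\zeta^2-\kappa^2$. For $\kappa\ne0$, the linearized Euler operator at the shear flow $\tanh\zeta$ is
\[
\mathcal R_\kappa=-i\kappa\big(\tanh\zeta-(\tanh\zeta)''\Delta_\kappa^{-1}\big).
\]
It is bounded on $H^{-1}(\RR)$. Its instability is classical \cite{Michalke}. We include a proof of the precise statement that we need.

\begin{lemma}\label{lem:ray}
If $0<|\kappa|<1$, the spectrum of $\mathcal R_\kappa$ in the open right half-plane consists of one algebraically simple eigenvalue $\Sigma(\kappa)>0$. If $|\kappa|\ge1$, it is empty, and we set $\Sigma(\kappa)=0$.
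\end{lemma}

\begin{proof}
The operator is a compact perturbation of $-i\kappa\tanh\zeta$. So its spectrum off the imaginary axis consists of isolated eigenvalues of finite multiplicity. Let $\mathsf s=\sqrt2\sech\zeta$, so that $(\tanh\zeta)''=-\mathsf s^2\tanh\zeta$. The eigenvalue equation shows that generalized eigenfunctions have the form $\mathsf sf$ with $f\in L^2$. On $f$, the operator acts as
\[
\mathcal R'=-i\kappa\tanh\zeta\;\mathcal B,\qquad \mathcal B=1+\mathsf s\Delta_\kappa^{-1}\mathsf s .
\]
By the explicit spectrum of the P\"oschl--Teller potentials, the compact operator $1-\mathcal B$ has the simple eigenvalues $2/((n+|\kappa|)(n+1+|\kappa|))$, $n\ge0$, with parity $(-1)^n$. Hence $\mathcal B$ is coercive on odd functions. On even functions it has one negative direction if $|\kappa|<1$, and none otherwise.

On odd functions, $(\mathcal R')^2$ is self-adjoint for $\jap{\mathcal B\cdot,\cdot}$, with quadratic form $-\jap{\mathcal B\mathcal R'f,\mathcal R'f}$. The map $\mathcal R'$ sends odd functions injectively onto a dense set of even functions. So the positive spectrum of this square is one simple eigenvalue $\Sigma^2$ if $|\kappa|<1$, and is empty otherwise. If $f$ is the eigenfunction, then $f+\Sigma^{-1}\mathcal R'f$ is an eigenfunction of $\mathcal R'$.

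Conversely, $\mathcal R'$ anticommutes with the reflection $\zeta\mapsto-\zeta$. So the odd part maps the generalized eigenspace of any eigenvalue $\Sigma'\ne0$ injectively into that of $(\Sigma')^2$ for the square. The lemma follows.
\end{proof}

By perturbation theory, $\Sigma$ is continuous on $\cK$. Let $\kappa_0=1/2$ and $\Sigma_0=\Sigma(\kappa_0)$.

\subsection{Reduction to one layer}
In this section we divide $L^2$ norms on $\TT\times\RR$ by $\ell^{1/2}$, which does not affect Proposition \ref{prop:window}. Let
\[
\cE=\|u\|+L\|\omega\|+A^{-1/2}\big(\|\theta\|+L\|\de_x\theta\|\big)+A^{-1}L\|\de_y\theta\| .
\]
Perform the $L^2$ estimate for each of the five terms. By (b), all terms that involve $\theta$ or $\nabla\bar\rho$, including the commutators of $\nabla$ with $\bar D$, contribute at most $A^{1/2}T^{o(1)}\cE$. Of the others, only $u^y\de_y\bar U^x$ and $Lu^y\de_y\bar\omega$ can exceed $o(A)\cE$. So \eqref{eq:layer} gives
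\begin{equation}\label{eq:cE}
\ddt\cE\le o(A)\cE+C'A\|\sech^2(z/\ell)\,u^y\|,
\end{equation}
where $C'$ is independent of $\kappa_1$.

For $|z|<\pi$, use the coordinate $\zeta=z/\ell$ across the layer and $q=v+z/t$ along it. Then
\begin{equation}\label{eq:qz}
\begin{gathered}
L\de_x=\frac Tt\hbar\de_q+\frac1T\de_\zeta,\qquad L\de_y=-\frac{jt}T\de_\zeta,\\
\bar D=\de_t+\frac T{tL}\Big(\bar\mu+\bar u^x_{\ne}-\frac zt\Big)\hbar\de_q+\frac{\bar V^z}\ell\de_\zeta .
\end{gathered}
\end{equation}
Fix $\varphi\in C_c^\infty(-1,1)$ with unit $L^2$ norm. The wave packet transform (see \cite{CF})
\[
\cT f(q_0,\kappa,\zeta)=\Big(\frac T{2\pi\hbar}\Big)^{1/2}\int\varphi(T(q-q_0))\,\e^{-i\kappa q/\hbar}f(q,\zeta)\,\mathrm dq
\]
is an isometry from $L^2(\mathrm dq)$ into $L^2(\mathrm dq_0\,\mathrm d\kappa)$. We have $\hbar T\le1/T$, and $|v-q_0|\lesssim1/T$ on the support of the window. Plancherel's theorem in $\kappa$ therefore gives, for any coefficient $b(z,v)$,
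\begin{equation}\label{eq:T}
\|\cT(\hbar\de_qf)-i\kappa\cT f\|\lesssim\frac{\|f\|}T,\qquad \|\cT(bf)-b(\ell\zeta,q_0)\cT f\|\lesssim\frac{\|\de_vb\|_{L^\infty}\|f\|}T .
\end{equation}

Let $\chi_0$ be a cutoff equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Set
\[
\chi(\zeta)=\sech(\tau\zeta)\,\chi_0(\zeta/Z),\qquad \bff=(\bff_1,\bff_2)=\chi\,\cT(L\omega,\ A^{-1/2}\theta).
\]
We regard $\bff$ as a function of $(q_0,\kappa)\in\RR\times\cK$ with values in $\mathcal H=H^{-1}(\RR)^2$. Its norm $\|\bff\|$ is that of $L^2(\RR\times\cK;\mathcal H)$, so that $\|\bff\|\lesssim\cE$.

Evaluate the following coefficients at $(z,v)=(\ell\zeta,q_0)$:
\[
\mathsf U=\frac{\bar u^x_{\ne}-z/t}{AL},\qquad \mathsf U_2=-\frac{L\de_y\bar\omega}A,\qquad \mathsf N=-\frac{\de_y\bar\rho}A .
\]
Since $\ell Z\to0$, \eqref{eq:ST}, \eqref{eq:Xbar} and \eqref{eq:small} show that on $I$, in $W^{1,\infty}(|\zeta|\le4Z)$,
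\[
\mathsf U=\fg(q_0)\tanh\zeta+O(\tau),\qquad \mathsf U_2=\fg(q_0)(\tanh\zeta)''+O(\tau),\qquad \mathsf N=O(1).
\]
Their time derivatives are $O(1/T)$. Using $\chi_0(\zeta/2Z)$, we glue them outside $|\zeta|\le2Z$ to $\fg\tanh\zeta$, $\fg(\tanh\zeta)''$ and $0$. The same bounds then hold on $\RR$.

With $\kappa'=\kappa T/t$ and $j=j(t,q_0)$, define
\begin{gather*}
\mathcal V=i\kappa'\Big[\Big(\frac{jt}T\Big)^2\big(\de_\zeta+\tau\tanh(\tau\zeta)\big)^2-\kappa'^2\Big]^{-1}:H^{-1}\to H^1,\\
\cL\bff=-i\kappa'\mathsf U\bff+\big(\mathsf U_2\mathcal V\bff_1-i\kappa'\beta^2A^{-1/2}\bff_2,\ \ A^{-1/2}\mathsf N\,\mathcal V\bff_1\big).
\end{gather*}
Let $\cL^0_\kappa=\diag(\mathcal R_\kappa,-i\kappa\tanh\zeta)$. As operators on $\mathcal H$, uniformly on $I\times\RR\times\cK$,
\begin{equation}\label{eq:Lclose}
\|\cL-\fg(q_0)\cL^0_\kappa\|\le C\tau,\qquad \|\de_t\cL\|\le C/T .
\end{equation}

\begin{lemma}\label{lem:fiber}
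On $\RR\times\cK$ we have $\chi\cT u^y=\mathcal V\bff_1+\mathbf r'$ and
\begin{equation}\label{eq:fiber}
\de_t\bff=(A\cL-i\Omega)\bff+\mathbf r,\qquad \Omega=\kappa'\bar\mu(t,q_0)/L\in\RR,
\end{equation}
where $\|\mathbf r\|+A\|\mathbf r'\|_{L^2H^1_\zeta}\le AT^{-1+C\delta}\cE$.
\end{lemma}

\begin{proof}
By \eqref{eq:qz}, $\cE$ controls $u$, $\hbar\de_qu$ and $\de_\zeta u$ in $L^2$. Apply $\cT$ to $L^2\Delta u^y=L\de_x(L\omega)$, written in divergence form. By \eqref{eq:T},
\[
\big[(jt/T)^2\de_\zeta^2-\kappa'^2\big]\cT u^y=i\kappa'\cT(L\omega)
\]
on $|\zeta|\le4Z$, up to an error $O(\cE/T)$ in $L^2H^{-1}_\zeta$. Now multiply by $\chi$. The factor $\sech(\tau\zeta)$ conjugates $\de_\zeta$ to $\de_\zeta+\tau\tanh(\tau\zeta)$. The commutator with $\chi_0(\zeta/Z)$ is supported in $|\zeta|\ge Z$, so it is $O(\e^{-\tau Z}\cE)$. Since $c_1>1$, we have $\e^{-\tau Z}\le1/T$ for large $T$. This is where the thinness of the layers is used. The bound on $\mathbf r'$ follows.

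Next apply $\chi\cT$ to $L$ times $\bar D\omega=-u\cdot\nabla\bar\omega-\beta^2\de_x\theta$, and to $A^{-1/2}$ times $\bar D\theta=-u\cdot\nabla\bar\rho$. There are four kinds of errors.

\emph{Transport along the layer.} By \eqref{eq:small}, the coefficient $b$ of $\hbar\de_q$ in \eqref{eq:qz} satisfies $|b|+|\de_vb|\le AT^{C\delta}$. We write $b\hbar\de_qf=\hbar\de_q(bf)-\hbar(\de_vb)f$ and use \eqref{eq:T}.

\emph{Transport across the layer.} The operator $\ell^{-1}\bar V^z\de_\zeta$ maps $L^2_\zeta$ to $H^{-1}_\zeta$ with norm at most $AT^{-2+C\delta}$.

\emph{Horizontal derivatives.} The terms $Lu^x\de_x\bar\omega$ and $A^{-1/2}u^x\de_x\bar\rho$ are at most $AT^{-1+C\delta}\cE$. So is the error in replacing $\cT(L\de_x\theta)$ by $i\kappa'\cT\theta$.

\emph{Terms containing $u^y$.} The coefficients $L\de_y\bar\omega$ and $A^{-1/2}\de_y\bar\rho$, and their $v$-derivatives, are at most $AT^{o(1)}$. We freeze them by \eqref{eq:T} and substitute $\chi\cT u^y=\mathcal V\bff_1+\mathbf r'$.

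Each error is bounded by $AT^{-1+C\delta}\cE$.
\end{proof}

Frequencies outside $\cK$ contribute little to \eqref{eq:cE}. Let $\mathsf v=\chi\cT u^y$. Then
\[
\|\sech^2(z/\ell)u^y\|\lesssim\|\sech\zeta\;\mathsf v\|_{L^2_{q_0,\kappa,\zeta}}+o(1)\cE .
\]
On $|\kappa|\ge\kappa_1$, \eqref{eq:T} gives $\|\mathsf v\|\lesssim\cE/\kappa_1$. On $|\kappa|\le1/\kappa_1$, the condition $\dv u=0$ and \eqref{eq:qz} give $\|\de_\zeta\mathsf v\|\lesssim(\kappa_1^{-1}+\tau)\cE$. Hence, in this range,
\[
\|\mathsf v\|_{L^2_{q_0,\kappa}L^\infty_\zeta}\lesssim\|\mathsf v\|^{1/2}\|\de_\zeta\mathsf v\|^{1/2}\lesssim(\kappa_1^{-1}+\tau)^{1/2}\cE .
\]
These constants are independent of $\kappa_1$. On $\cK$ we use Lemma \ref{lem:fiber}. We can therefore fix $\kappa_1>2$ so that, for small $\tau$,
\begin{equation}\label{eq:cE2}
\ddt\cE\le\tfrac14\Sigma_0A\,\cE+CA\|\bff\| .
\end{equation}

\subsection{The unstable amplitude}
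Consider the compact set
\[
\mathcal O=\{(q_0,\kappa)\in\RR\times\cK:\ \fg(q_0)\Sigma(\kappa)\ge\Sigma_0/8\}.
\]
On $\mathcal O$, let $\mathsf P^0$ be the spectral projection of $\cL^0_\kappa$ for $\Sigma(\kappa)$, and let $\mathsf l$ be a unit left eigenfunctional, continuous in $\kappa$. Outside $\mathcal O$, let $\mathsf P^0=0$. By Lemma \ref{lem:ray}, the Cauchy integral for the exponential, and compactness of the set of values $(\fg,\kappa)$,
\begin{equation}\label{eq:semi}
\|\e^{t'\fg\cL^0_\kappa}(1-\mathsf P^0)\|\le C\e^{\Sigma_0t'/4},\qquad t'\ge0 .
\end{equation}

By \eqref{eq:Lclose}, on $\mathcal O$ the operator $\cL$ has a simple eigenvalue $\Sigma_t=\fg\Sigma+O(\tau)$ with Riesz projection $\mathsf P=\mathsf P^0+O(\tau)$. Both have time derivative $O(1/T)$. Define the scalar function $\fa=\mathsf l(\mathsf P\bff)\in L^2(\mathcal O)$. Then \eqref{eq:fiber} gives
\begin{equation}\label{eq:amp}
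\de_t\fa=(A\Sigma_t-i\Omega)\fa+\mathsf r,\qquad \|\mathsf r\|\le AT^{-1+C\delta}\cE .
\end{equation}
For small $\tau$ we also have $\|\bff\|\le C\|\fa\|+C\|(1-\mathsf P^0)\bff\|$.

We now show that $\fa$ controls the whole solution. For a function $m$ of time, write
\[
m^\star(t)=\sup_{T\le t'\le t}\e^{-\Sigma_0A(t'-T)/2}m(t').
\]
The scalar $\Omega$ only contributes a phase. So Duhamel's formula in \eqref{eq:fiber}, with \eqref{eq:Lclose} and \eqref{eq:semi}, gives
\[
\|(1-\mathsf P^0)\bff\|^\star\le C\cE(T)+C\tau\cE^\star .
\]
By \eqref{eq:cE2}, $\cE^\star\le\cE(T)+C\|\bff\|^\star$. For small $\tau$ we conclude that
\begin{equation}\label{eq:slave}
\cE^\star\le C\cE(T)+C\|\fa\|^\star\qquad\text{on }I .
\end{equation}

\subsection{Proof of Proposition \ref{prop:window}}
Bumps are dense in $H^1(\RR)$, so there is a bump $\psi_1$ with $\mathsf l(\Delta_{\kappa_0}\psi_1,0)\ne0$ at $\kappa=\kappa_0$. Let $\varphi_1\ne0$ be a bump supported where $\fg>15/16$. At time $T$, take $\theta=0$ and
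\[
u=\nabla^\perp\big(L\,\e^{i\kappa_0q/\hbar}\varphi_1(q)\psi_1(\zeta)\big).
\]
The Fourier transform in $(z,v)$ of this stream function is a constant multiple of
\[
L\ell\,\widehat\varphi_1(\eta-\kappa_0/\hbar)\,\widehat\psi_1(\ell(k-\eta/T)).
\]
This gives $\|u(T)\|_1\le\exp(T^{2s_1+o(1)})$.

By \eqref{eq:qz}, $\cE(T)\approx1$ and $L\omega=\e^{i\kappa_0q/\hbar}\varphi_1\Delta_{\kappa_0}\psi_1+o(1)$ in $L^2$. Up to $o(1)$, the transform of $L\omega$ is supported where $|\kappa-\kappa_0|\le T^{-1/2}$ and $\fg(q_0)\ge15/16$. Define the mean growth rate
\[
\mathsf n(t)=\|\fa\|^{-2}\int_{\mathcal O}\Re\Sigma_t\,|\fa|^2 .
\]
For small $\tau$ and large $T$, we obtain $\cE(T)\le C\|\fa(T)\|$ and $\mathsf n(T)\ge\frac78\Sigma_0$. By \eqref{eq:slave}, there is $C_2$ such that $\cE\le C_2\|\fa\|$ on any interval $[T,t]\subset I$ on which $\e^{-\Sigma_0At/2}\|\fa\|$ is nondecreasing.

Suppose that $\cE\le2C_2\|\fa\|$ and $\mathsf n\ge\frac58\Sigma_0$ on $[T,t]$. By \eqref{eq:amp},
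\[
\ddt\log\|\fa\|\ge A\mathsf n-\frac{\|\mathsf r\|}{\|\fa\|}\ge\frac12\Sigma_0A .
\]
So in fact $\cE\le C_2\|\fa\|$. Differentiating $\mathsf n$ and completing the square, we find
\begin{align*}
\ddt\mathsf n&=\|\fa\|^{-2}\int_{\mathcal O}\Big(\de_t\Re\Sigma_t\,|\fa|^2+2A(\Re\Sigma_t-\mathsf n)^2|\fa|^2+2(\Re\Sigma_t-\mathsf n)\Re(\bar\fa\,\mathsf r)\Big)\\
&\ge-\frac CT-\frac{\|\mathsf r\|^2}{2A\|\fa\|^2}\ \ge\ -\frac CT-AT^{-2+C\delta}.
\end{align*}
Since $a<1$, the last term is $o(1/T)$. Hence $\mathsf n\ge\frac78\Sigma_0-C\tau\ge\frac34\Sigma_0$, once $\tau$ is fixed small enough. Both hypotheses have been improved, so they hold on all of $I$.

It follows that $\cE((1+\tau)T)\gtrsim\exp(\Sigma_0\tau AT/2)$. On the other hand, \eqref{eq:cE} gives $\cE\le\e^{o(AT)}(1+\sup_I\|u\|)$ on $I$. A constant multiple of the real or the imaginary part of $w$ has the required properties. \qed

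\section{Growth from the initial time}\label{sec:back}

It remains to prove part (c) of Proposition \ref{prop:growth}. The solution $w^*$ of Proposition \ref{prop:window} could be large at time zero. We show that in this case another solution grows on $[0,T]$. Let
\[
\mathsf G=1+\sup\big\{\|u(t)\|:\ 0\le t\le2T,\ \|w(0)\|_{\G^\lambda_s}\le1\big\},
\]
where $w$ ranges over the real solutions of \eqref{eq:lin} with $F=F'=0$. We must show that $\log\mathsf G\gtrsim AT$.

\subsection{Frequency localization}
Apply \eqref{eq:euler} to $w^*$ backward in time, with index $s_1$, $\lambda(T)=1$ and $\dot\lambda=C\|\bar V\|_1$. By \eqref{eq:all}, $\lambda(0)\ge1/2$ and the growth factor is at most $\exp(CT^{1+a})$. Since $1+a=2s_*<2s_1$,
\[
\|w^*(0)\|_{1/2}\le\exp(T^{2s_1+o(1)}).
\]
Let $K=T^{2+\delta}$. Then $\|(1-\Pi_K)w^*(0)\|\le\exp(-T^{2s_1})$. By (b), the linearized flow amplifies $L^2$ norms by at most $\e^{CAT}$ on $[0,2T]$, so this part of the datum stays bounded by $1$.

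The hypothesis $\alpha<2(s_*-s)$ means that $2s<1+a-\alpha$. For small $\delta$ it gives $K^s=o(AT)$, and so $\|\Pi_Kf\|_{\G^\lambda_s}\le\e^{o(AT)}\|\Pi_Kf\|$. Therefore
\begin{equation}\label{eq:one}
\e^{cAT}\le1+\e^{o(AT)}\,\mathsf G\,\|\Pi_Kw^*(0)\| .
\end{equation}

\subsection{Duality}
Let $d^*$ be the displacement of $w^*$ with $d^*(T)=0$. Since $\theta^*(T)=0$, Lemma \ref{lem:jac} gives $\theta^*=-d^*\cdot\nabla\bar\rho$ at all times. Put $(d_0,\vartheta_0)=\Pi_Kw^*(0)$. Let $w$ and $d$ be the solution and the displacement with data
\[
d(0)=d_0,\qquad \theta(0)=-d_0\cdot\nabla\bar\rho,\qquad u(0)=\PP\Big(\sum_id_0^i\nabla\bar U^i-d_0\cdot\nabla\bar U+\vartheta_0\nabla\bar\rho\Big).
\]
Both $d$ and $d^*$ are divergence-free and solve $\bar D^2d+\nabla^2\bar P\,d+\nabla p=0$, each with its own pressure. The Hessian is symmetric, so
\[
\int\big(d\cdot\bar Dd^*-d^*\cdot\bar Dd\big)
\]
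is constant in time. At time $T$ it equals $\int d\cdot u^*$. At time zero, by the choice of $u(0)$, it equals $\int(d_0\cdot u^*+\vartheta_0\theta^*)$. Hence
\[
\|\Pi_Kw^*(0)\|^2=\int d(T)\cdot u^*(T)\le\|d(T)\| .
\]

By (b) and the equation for $d$,
\[
\ddt\big(\|d^x\|+A^{1/2}\|d^y\|\big)\lesssim A^{1/2}\big(\|d^x\|+A^{1/2}\|d^y\|+\|u\|\big).
\]
By \eqref{eq:prod}, $\|w(0)\|_{\G^\lambda_s}\le\e^{o(AT)}\|\Pi_Kw^*(0)\|$. Since $A^{1/2}T=o(AT)$, it follows that
\[
\|d(T)\|\le\e^{o(AT)}\,\mathsf G\,\|\Pi_Kw^*(0)\| .
\]
Thus $\|\Pi_Kw^*(0)\|\le\e^{o(AT)}\mathsf G$. Inserting this in \eqref{eq:one} gives $\mathsf G^2\ge\e^{(c-o(1))AT}$. This completes the proof of Proposition \ref{prop:growth}. \qed

\begin{thebibliography}{99}
\bibitem{AN} S. Agmon and L. Nirenberg, \emph{Lower bounds and uniqueness theorems for solutions of differential equations in a Hilbert space}, Comm. Pure Appl. Math. 20 (1967).
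\bibitem{ABC} L. Alp\"oge, T. Buckmaster and M. P. Coiculescu, \emph{Finite-time singularity formation for the three-dimensional Euler equations}, arXiv:2611.26772.
\bibitem{Arnold} V. Arnold, \emph{Sur la g\'eom\'etrie diff\'erentielle des groupes de Lie de dimension infinie et ses applications \`a l'hydrodynamique des fluides parfaits}, Ann. Inst. Fourier 16 (1966).
\bibitem{BGS} C. Bardos, Y. Guo and W. Strauss, \emph{Stable and unstable ideal plane flows}, Chinese Ann. Math. Ser. B 23 (2002).
\bibitem{BBCZD} J. Bedrossian, R. Bianchini, M. Coti Zelati and M. Dolce, \emph{Nonlinear inviscid damping and shear-buoyancy instability in the two-dimensional Boussinesq equations}, Comm. Pure Appl. Math. 76 (2023), 3685--3768; arXiv:2103.13713.
\bibitem{BM} J. Bedrossian and N. Masmoudi, \emph{Inviscid damping and the asymptotic stability of planar shear flows in the 2D Euler equations}, Publ. Math. Inst. Hautes \'Etudes Sci. 122 (2015).
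\bibitem{BCZD} R. Bianchini, M. Coti Zelati and M. Dolce, \emph{Linear inviscid damping for shear flows near Couette in the 2D stably stratified regime}, Indiana Univ. Math. J. 71 (2022).
\bibitem{CF} A. C\'ordoba and C. Fefferman, \emph{Wave packets and Fourier integral operators}, Comm. Partial Differential Equations 3 (1978).
\bibitem{DM} Y. Deng and N. Masmoudi, \emph{Long-time instability of the Couette flow in low Gevrey spaces}, Comm. Pure Appl. Math. 76 (2023); arXiv:1803.01246.
\bibitem{EN} A. Enciso and M. Nualart, \emph{Linear inviscid damping for stably stratified Boussinesq flows}, arXiv:2510.27278.
\bibitem{FR} E. Frieman and M. Rotenberg, \emph{On hydromagnetic stability of stationary equilibria}, Rev. Modern Phys. 32 (1960).
\bibitem{Grenier} E. Grenier, \emph{On the nonlinear instability of Euler and Prandtl equations}, Comm. Pure Appl. Math. 53 (2000).
\bibitem{Hartman} R. J. Hartman, \emph{Wave propagation in a stratified shear flow}, J. Fluid Mech. 71 (1975).
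\bibitem{HIZ} S. He, S. Iyer and W. Zhao, \emph{Nonlinear inviscid damping of Couette flow with vorticity perturbations supported up to the boundary}, arXiv:2610.29975.
\bibitem{Howard} L. N. Howard, \emph{Note on a paper of John W. Miles}, J. Fluid Mech. 10 (1961).
\bibitem{IJ} A. D. Ionescu and H. Jia, \emph{Non-linear inviscid damping near monotonic shear flows}, Acta Math. 230 (2023).
\bibitem{LO} C. D. Levermore and M. Oliver, \emph{Analyticity of solutions for a generalized Euler equation}, J. Differential Equations 133 (1997).
\bibitem{Lin} Z. Lin, \emph{Nonlinear instability of ideal plane flows}, Int. Math. Res. Not. (2004).
\bibitem{MSZ} N. Masmoudi, B. Said-Houari and W. Zhao, \emph{Stability of Couette flow for 2D Boussinesq system without thermal diffusivity}, arXiv:2010.01612.
\bibitem{MZ} N. Masmoudi and W. Zhao, \emph{Nonlinear inviscid damping for a class of monotone shear flows in a finite channel}, Ann. of Math. 199 (2024).
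\bibitem{Michalke} A. Michalke, \emph{On the inviscid instability of the hyperbolic-tangent velocity profile}, J. Fluid Mech. 19 (1964).
\bibitem{Miles} J. W. Miles, \emph{On the stability of heterogeneous shear flows}, J. Fluid Mech. 10 (1961).
\bibitem{YL} J. Yang and Z. Lin, \emph{Linear inviscid damping for Couette flow in stratified fluid}, J. Math. Fluid Mech. 20 (2018).
\bibitem{Zi} C. Zillinger, \emph{On stability estimates for the inviscid Boussinesq equations}, arXiv:2209.01950.
\end{thebibliography}

\end{document}
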